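\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\diff}{\mathrm{Diff}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\inv}{^{-1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\title[Measure rigidity for non-amenable groups on surfaces]{Measure rigidity for non-amenable groups of surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a countable group of $C^2$-diffeomorphisms of a closed surface preserve an ergodic probability measure $\mu$. We prove that either the orbit equivalence relation is hyperfinite or, for every element $f$ of the group, almost every ergodic component of $\mu$ with positive entropy is SRB for $f$ or for $f\inv$. If some area-preserving element has positive entropy, the second alternative implies that $\mu$ is absolutely continuous. No irreducibility or expansion of the derivative cocycle is assumed.

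As a consequence, Rudolph's theorem holds for every non-amenable group of real-analytic, area-preserving diffeomorphisms of a closed surface: a singular invariant measure has zero entropy for all elements of the group.
\end{abstract}

\maketitle

\section{Introduction}

One hyperbolic map preserves a large supply of singular measures of positive entropy. Two sufficiently unrelated maps are expected to preserve none in common. The model result is due to Rudolph \cite{Ru}: Lebesgue measure is the only ergodic measure of positive entropy for the semigroup generated by $\times2$ and $\times3$ on the circle. Theorems of this type were proved for commuting toral automorphisms by Katok and Spatzier \cite{KS}, and for nonuniformly hyperbolic abelian actions of maximal rank by Kalinin, Katok, and Rodriguez Hertz \cite{KKRH}. For non-abelian groups acting on homogeneous spaces, Benoist and Quint \cite{BQ} classified all stationary measures under an algebraic hypothesis on the group.

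For general groups of surface diffeomorphisms, the basic result is that of Brown and Rodriguez Hertz \cite{BRH14,BRH17}. They showed that an ergodic stationary measure of positive entropy is SRB unless its stable distribution is non-random, in which case the group preserves a measurable line field. For an invariant measure with an ergodic hyperbolic element, they deduced the SRB property whenever the group does not preserve the pair of Oseledets line fields of that element \cite[Section 5.1]{BRH17}.

The exceptional alternative is a property of the unknown measure, and is not visible in the group. Later classification theorems exclude it by a hypothesis of irreducibility or uniform expansion \cite{Ch,BEFRH,BZ}, or work in a setting with additional structure. Brown \cite{Br} studied the stabilizers of invariant measures of Anosov diffeomorphisms of the torus. Cantat and Dujardin \cite{CD} treated automorphisms of real projective surfaces using complex geometry, and Dujardin \cite{Du} studied polynomial automorphisms of $\mathbb C^2$ with a common equilibrium measure.

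In this article we treat the exceptional alternative for invariant measures of arbitrary $C^2$ actions. We show that a measure of positive entropy with no SRB property forces the action to be orbit equivalent to a single transformation. For analytic diffeomorphisms, this leaves a hypothesis on the abstract group alone. For instance, we obtain the following.
\begin{quote}
\emph{Let $f$ and $g$ be real-analytic, area-preserving diffeomorphisms of a closed surface that generate a free group of rank two. Then every ergodic measure for this group is absolutely continuous or has zero entropy for every word in $f$ and $g$.}
\end{quote}

The proof compares two estimates. By \cite{BRH17}, a symmetric random walk preserving a singular, non-atomic measure has vanishing Lyapunov exponents, so its typical words have subexponential distortion. If the orbits are not amenable, the walk reaches exponentially many points, and two such words have nearly the same $1$-jet. Their quotient is close to the identity and preserves $\mu$ exactly. Our main lemma shows that this is incompatible with fractional stable and unstable dimensions. We have no lower bound for the displacement of the quotient, which may be far smaller than any exponential in the word length. The point of the main lemma is that it needs none.

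Several ideas come from earlier work. The use of elements close to the identity follows Ghys \cite{Gh} and Rebelo \cite{Re}, and their link with amenability of orbit relations goes back to Carri\`ere and Ghys \cite{CG}. Comparing the entropy of a random walk with the number of available small cells is familiar from Hochman's work \cite{Ho14}. Smooth symmetries of singular $\times m$-invariant measures are studied in \cite{Ho12}. The entropy criterion for amenability is that of Kaimanovich and Vershik \cite{KV}.

\section{Preliminary definitions and constructions}

Throughout, $M$ is a closed, connected $C^\infty$ surface with a Riemannian metric and area $m$. The words \emph{absolutely continuous} and \emph{singular} refer to $m$. A set of diffeomorphisms \emph{preserves area} if its elements preserve a common measure with positive continuous density.

\subsection{Random compositions}
Let $\nu$ be a finitely supported probability measure on $\diff^2(M)$, and let $\Gamma_\nu$ be the group generated by its support. We write $\check\nu$ for the image of $\nu$ under $g\mapsto g\inv$, and call $\nu$ \emph{symmetric} if $\check \nu=\nu$. For $\xi=(f_i)_{i\in\Z}$ and $n\ge 0$ put
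\[f^n_\xi=f_{n-1}\circ\dots\circ f_0,\qquad f^{-n}_\xi=f_{-n}\inv\circ\dots\circ f_{-1}\inv.\]
Let $\mu$ be an ergodic $\Gamma_\nu$-invariant probability measure. Then $\nu^\Z\times\mu$ is invariant and ergodic for the skew product $F(\xi,x)=(\sigma\xi,f_0(x))$, where $\sigma$ is the shift. We write $\lambda^-\le\lambda^+$ for the fiber-wise Lyapunov exponents and $h_\mu(\nu)$ for the fiber entropy. We have $h_\mu(\check\nu)=h_\mu(\nu)$.

When $\lambda^-<0<\lambda^+$, there are stable and unstable lines $E^s_\xi(x)$, $E^u_\xi(x)$ and curves $W^s_\xi(x)$, $W^u_\xi(x)$. We say $\mu$ is \emph{SRB for $\nu$} if, for almost every $\xi$, its conditional measures on the curves $W^u_\xi$ are absolutely continuous with respect to arc length. The stable distribution is \emph{non-random} if it agrees almost surely with a $\Gamma_\nu$-invariant measurable line field on $M$. See \cite{LQ,BRH14}. Taking $\nu=\delta_f$ gives the usual notions for one diffeomorphism.

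\subsection{Hyperfinite and Liouville actions}
Let $\Gamma\subset\diff^2(M)$ be a countable group preserving a probability measure $\mu$. The action is \emph{hyperfinite} if, off a null set, its orbit relation is an increasing union of Borel equivalence relations with finite classes. Equivalently, its orbits are those of a single measure-preserving transformation. An essentially free action of a non-amenable group is never hyperfinite.

We use the Connes--Feldman--Weiss theorem \cite{CFW} in the following form; see also \cite{Ka}. The action is hyperfinite if there are measurable families $x\mapsto q_k^x$ of probability measures on the orbits $\Gamma x$ such that
\begin{equation}\label{eq:reiter}
\lim_{k\to\infty}\|q_k^{g(x)}-q_k^x\|_1=0\quad\text{for every $g\in\Gamma$ and $\mu$-a.e.\ $x$.}
\end{equation}

Given a finitely supported $\nu$ on $\Gamma$, let $p_n^x$ be the distribution of the point $f^n_\xi(x)$, and let $H_n(x)$ be the Shannon entropy of $p_n^x$.

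\begin{definition}
The action is \emph{Liouville} if, for every finitely supported symmetric probability measure $\nu$ on $\Gamma$, we have $H_n(x)/n\to0$ for $\mu$-a.e.\ $x$.
\end{definition}

The next statement is standard (compare \cite{KV}), and we include its proof.

\begin{proposition}\label{prop:liouville}
A Liouville action is hyperfinite.
\end{proposition}

\begin{proof}
Let $S_k$ be finite symmetric sets that contain the identity and increase to $\Gamma$. Fix $k$, let $\nu$ be uniform on $S_k$, and put $\bar H_n=\int H_n\,d\mu$. Since $H_n\le n\log|S_k|$, dominated convergence gives $\bar H_n=o(n)$. We have $p_n^x=\int p_{n-1}^{g(x)}\,d\nu(g)$. Writing $\mathrm{KL}$ for relative entropy, the invariance of $\mu$ and Pinsker's inequality give
\[
\bar H_n-\bar H_{n-1}=\iint \mathrm{KL}\big(p_{n-1}^{g(x)}\,\big\|\,p_n^x\big)\,d\nu\,d\mu
\ge\frac12\iint\big\|p_{n-1}^{g(x)}-p_n^x\big\|_1^2\,d\nu\,d\mu .
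\]
The left side takes arbitrarily small values. As the identity belongs to $S_k$, we can choose $n$ so that $q_k^x=p_{n-1}^x$ satisfies $\int\|q_k^{g(x)}-q_k^x\|_1\,d\mu\le2^{-k}$ for all $g\in S_k$. This implies \eqref{eq:reiter}.
\end{proof}

\section{Statement of results: groups of surface diffeomorphisms}

Our main result is the following dichotomy.

\begin{theorem}\label{thm:main}
Let $\Gamma\subset\diff^2(M)$ be a countable group and let $\mu$ be an ergodic $\Gamma$-invariant probability measure. Then either
\begin{enumerate}
\item for every $f\in\Gamma$, almost every $f$-ergodic component of $\mu$ has zero entropy, is SRB for $f$, or is SRB for $f\inv$, or
\item the action of $\Gamma$ on $(M,\mu)$ is Liouville, and hence hyperfinite.
\end{enumerate}
\end{theorem}

In the conservative case, the SRB property becomes absolute continuity.

\begin{theorem}\label{thm:area}
Let $\Gamma$ and $\mu$ be as in Theorem \ref{thm:main}. Assume some $f\in\Gamma$ preserves area and has $h_\mu(f)>0$. Then either $\mu$ is absolutely continuous or the action is hyperfinite.

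If all of $\Gamma$ preserves area, then in the first case $\mu$ is the normalized restriction of the invariant area to an invariant set.
\end{theorem}

For analytic diffeomorphisms, the second alternative can be excluded from the group structure. Amenability below refers to the discrete topology, and $\mu$ need not be ergodic.

\begin{theorem}\label{thm:analytic}
Let $\Gamma$ be a non-amenable group of real-analytic diffeomorphisms of a closed, connected analytic surface, and let $\mu$ be a $\Gamma$-invariant probability measure. Then conclusion \textup{(1)} of Theorem \ref{thm:main} holds. If $\Gamma$ preserves area, the singular part of $\mu$ has zero entropy for every element of $\Gamma$.

The same holds for amenable $\Gamma$, provided it carries a finitely supported symmetric random walk of positive Avez entropy.
\end{theorem}

Finally, the entropy hypothesis may be placed on a random composition, as in \cite{BRH14}. For invariant measures and finitely supported walks, the next theorem replaces the alternative of a non-random stable distribution in \cite[Theorem 3.3]{BRH14} by hyperfiniteness.

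\begin{theorem}\label{thm:random}
Let $\nu$ be a finitely supported probability measure on $\diff^2(M)$, and let $\mu$ be an ergodic $\Gamma_\nu$-invariant probability measure with $h_\mu(\nu)>0$. If the action of $\Gamma_\nu$ is not hyperfinite, then $\mu$ is SRB for $\nu$ or for $\check\nu$. If moreover $\Gamma_\nu$ preserves area, then $\mu$ is absolutely continuous.
\end{theorem}

\begin{remark}
Theorem \ref{thm:analytic} is false for $C^\infty$ diffeomorphisms. Take an area-preserving map with a horseshoe, and add a free group of area-preserving maps supported in a disc disjoint from the horseshoe. Thus in the smooth category amenability must be imposed on the orbits, as in Theorem \ref{thm:main}.
\end{remark}

\begin{remark}
We do not treat stationary measures that are not invariant, or measures of zero entropy. In the dissipative case, we do not know whether a singular SRB measure can be preserved by a non-hyperfinite action.
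\end{remark}

\section{Background and notation}

\subsection{Charts}
Fix a finite atlas of $M$ whose charts extend smoothly past their closures. There is $\rho_0>0$ such that each $z\in M$ has a chart $U(z)$ containing the Riemannian ball $B_M(z,\rho_0)$. We identify charts with bounded open subsets of $\R^2$, and write $B(z,r)$ for Euclidean balls in the chart under consideration. Derivatives are computed in these charts. Euclidean and Riemannian norms are uniformly comparable.

\subsection{Entropy and dimension}\label{sec:dim}
Let $f\in\diff^2(M)$. Let $Z(f)$ be the set of points that are generic for an ergodic $f$-invariant measure of positive entropy. For $x\in Z(f)$, write $h=h(x)$ for the entropy of that measure, and $a=a(x)$ and $-b=-b(x)$ for its largest and smallest exponents. The Margulis--Ruelle inequality for $f$ and $f\inv$ gives $0<h\le\min\{a,b\}$. Define the $f$-invariant functions
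\[\delta^u=h/a,\qquad \delta^s=h/b,\qquad \delta=\delta^u+\delta^s .\]
By \cite{LY}, the measure is SRB for $f$ if and only if $\delta^u=1$, and SRB for $f\inv$ if and only if $\delta^s=1$. Put
\[Z_*(f)=\{x\in Z(f)\mid \delta^u(x)<1\text{ and }\delta^s(x)<1\}.\]
Conclusion (1) of Theorem \ref{thm:main} says exactly that $\mu(Z_*(f))=0$ for all $f\in\Gamma$.

We use Young's dimension formula \cite{Yo}, as extended to non-ergodic measures by Barreira and Wolf \cite{BW}.

\begin{proposition}\label{prop:dim}
Let $\mu$ be an $f$-invariant probability measure. For $\mu$-a.e.\ $x\in Z(f)$,
\[\mu(B_M(x,r))=r^{\delta(x)+o(1)}\qquad\text{as }r\to0.\]
\end{proposition}

The cited result applies to the normalized restriction of $\mu$ to $Z(f)$, which is hyperbolic. The density theorem for balls then gives the statement for $\mu$.

\subsection{Symmetric random walks}
The following is the invariant case of the theorem of Brown and Rodriguez Hertz.

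\begin{theorem}[{\cite[Theorem 3.1]{BRH17}}]\label{thm:BRH}
Let $\nu$ be finitely supported, and let $\mu$ be an ergodic $\Gamma_\nu$-invariant probability measure with $\lambda^-<0<\lambda^+$. Then the stable distribution is non-random, or $\mu$ is finitely supported, or $\mu$ is SRB for $\nu$.
\end{theorem}

We combine it with a standard consequence of Pesin theory.

\begin{lemma}\label{lem:ac}
Let $\nu$ and $\mu$ be as in Theorem \ref{thm:BRH}. If $\mu$ is SRB for both $\nu$ and $\check\nu$, then $\mu$ is absolutely continuous.
\end{lemma}

\begin{proof}
By ergodicity, $\mu$ is singular or absolutely continuous. Suppose $\mu(N)=1$ and $m(N)=0$ for a Borel set $N$. The substitution $f_i\mapsto f_{-i-1}\inv$ carries $\nu^\Z$ to $\check\nu^\Z$ and exchanges stable and unstable curves. So we may fix $\xi$ for which the conditional measures on both families are absolutely continuous.

For $\mu$-a.e.\ $x$, the set $N$ meets every neighborhood of $x$ in $W^s_\xi(x)$ in positive length. Hence some unstable curve $T$ contains a compact set $T_0$ of such points with positive length. We may assume that the local stable curves through $T_0$ have uniform size, vary continuously, and are transverse to $T$. After shrinking, $T$ is a leaf of a $C^1$ foliation by curves $T_t$ transverse to them. The stable holonomies between these transversals are absolutely continuous \cite[Chapter III]{LQ}. For almost every $t$, the set $N\cap T_t$ has zero length. By Fubini's theorem, $N$ has zero length in the local stable curve of almost every point of $T_0$, a contradiction.
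\end{proof}

\begin{corollary}\label{cor:zero}
Let $\nu$ be finitely supported and symmetric, and let $\mu$ be a singular, ergodic $\Gamma_\nu$-invariant probability measure. Then $\mu$ is finitely supported or $\lambda^-=\lambda^+=0$.
\end{corollary}

\begin{proof}
If $c(g,x)$ is an integrable additive cocycle, then $\int c(g\inv,\cdot)\,d\mu=-\int c(g,\cdot)\,d\mu$, and so $\iint c\,d\nu\,d\mu=0$. Taking $c=\log|\det D_xg|$ gives $\lambda^-+\lambda^+=0$.

Suppose $\lambda^+>0$. If the stable distribution were an invariant line field $V$, then taking $c=\log\|D_xg|_{V(x)}\|$ would give $\lambda^-=0$. If $\mu$ were SRB for $\nu=\check\nu$, it would be absolutely continuous by Lemma \ref{lem:ac}. Theorem \ref{thm:BRH} now shows that $\mu$ is finitely supported.
\end{proof}

\subsection{A bound on distortion}

\begin{lemma}\label{lem:distortion}
Let $g_1,g_2,\dots$ belong to a finite subset of $\diff^2(M)$, and put $w_n=g_n\circ\dots\circ g_1$ and $x_n=w_n(x)$. Assume $\log\|(D_xw_n)^{\pm1}\|=o(n)$, and let $\eps>0$. Then for all large $n$, read in the charts $U(x)$ and $U(x_n)$, the maps
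\[w_n\ \text{ on }B(x,e^{-\eps n})\qquad\text{and}\qquad w_n\inv\ \text{ on }B(x_n,e^{-\eps n})\]
have first and second derivatives bounded by $e^{\eps n}$.
\end{lemma}

\begin{proof}
Read $g_i$ in the charts $U(x_{i-1})$ and $U(x_i)$. These maps and their inverses are defined on balls of uniform radius, with second derivatives bounded by a constant $C_0$. Let $T\ge1$ be the largest norm of $D_{x_i}(g_j\circ\dots\circ g_{i+1})$ or of its inverse, over $0\le i\le j\le n$. By hypothesis $T=e^{o(n)}$. Put $\rho=e^{-\eps n}$, and take $n$ so large that $2C_0nT^2\rho\le1/2$ and $2T\rho$ is less than the uniform radius.

We show by induction on $j\le n$ that $|w_j(z)-x_j|\le2T\rho$ for $z\in B(x,\rho)$. If this holds before time $j$, then the derivatives of $g_1,\dots,g_j$ along the orbit of $z$ differ from those along the orbit of $x$ by at most $2C_0T\rho$. Expanding, each product of consecutive such derivatives has norm at most
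\[T(1+2C_0T^2\rho)^n\le2T.\]
The mean value theorem completes the induction. The chain rule then gives $\|Dw_n\|\le2T$ and $\|D^2w_n\|\le nC_0(2T)^3$ on $B(x,\rho)$, and both bounds are $e^{o(n)}$. The same argument applies to the reversed word.
\end{proof}

\section{The main lemma and proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{definition}
Let $x$ be a point of a chart $U$ and let $\tau>0$. A diffeomorphism $g$ is \emph{$\tau$-close to the identity at $x$} if
\begin{enumerate}
\item $|g(x)-x|\le\tau$ and $\|D_xg-I\|\le\tau$;
\item $g$ maps $B(x,\tau^{1/10})\subset U$ into $U$, and $\|D^2g\|\le\tau^{-1/10}$ on this ball.
\end{enumerate}
A group $\Gamma$ is \emph{discrete at $x$} in $U$ if, for all sufficiently small $\tau$, every $g\in\Gamma$ that is $\tau$-close to the identity at $x$ fixes $x$.
\end{definition}

\begin{lemma}[Main Lemma]\label{lem:main}
Let $\Gamma\subset\diff^2(M)$ be a countable group preserving a probability measure $\mu$, let $f\in\Gamma$, and let $U$ be a chart. Then $\Gamma$ is discrete at $\mu$-a.e.\ point of $Z_*(f)\cap U$.
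\end{lemma}

We prove this in Sections \ref{sec:prep} and \ref{sec:proof}. First we show how it is used.

\begin{proposition}\label{prop:count}
Let $\Gamma$ be a countable group preserving a singular probability measure $\mu$. Assume that in each chart, $\Gamma$ is discrete at $\mu$-a.e.\ point. Then the action is Liouville.
\end{proposition}

\begin{proof}
Let $\nu$ be a finitely supported symmetric probability measure on $\Gamma$. Almost every $\Gamma_\nu$-ergodic component of $\mu$ is singular. By Corollary \ref{cor:zero}, for $\mu$-a.e.\ $x$ either $\Gamma_\nu x$ is finite, or
\[\log\|(D_xf^n_\xi)^{\pm1}\|=o(n)\qquad\text{for almost every }\xi.\]
In the first case $H_n(x)$ is bounded. Fix $x$ of the second kind at which $\Gamma$ is discrete in $U(x)$, and fix $\eps>0$.

Call a word $w=f^n_\xi$ \emph{good} if it satisfies the conclusion of Lemma \ref{lem:distortion}. By that lemma, the probability that $f^n_\xi$ is good tends to $1$. To a good word attach a \emph{label}. It consists of the chart $U(w(x))$, together with the entries of $w(x)\in\R^2$ and of $D_xw\in\R^4$ rounded to multiples of $e^{-50\eps n}$. Since $\|D_xw\|\le e^{\eps n}$, there are $O(e^{304\eps n})$ labels.

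Let $w$ and $w'$ be good words with the same label, and put $g=(w')\inv\circ w\in\Gamma$. For large $n$,
\[w\big(B(x,e^{-3\eps n})\big)\subset B(w(x),e^{-2\eps n})\subset B(w'(x),e^{-\eps n}).\]
The chain rule gives $\|D^2g\|\le2e^{3\eps n}$ on $B(x,e^{-3\eps n})$. We also have $|g(x)-x|=O(e^{-49\eps n})$. Writing $\psi=(w')\inv$,
\[D_xg-I=\big(D_{w(x)}\psi-D_{w'(x)}\psi\big)D_xw+D_{w'(x)}\psi\,\big(D_xw-D_xw'\big),\]
which has norm $O(e^{-48\eps n})$. Thus, for large $n$, the map $g$ is $\tau$-close to the identity at $x$ with $\tau=e^{-40\eps n}$. By discreteness $g(x)=x$, that is, $w(x)=w'(x)$.

Hence good words send $x$ to only $O(e^{304\eps n})$ points. Conditioning on whether the word is good,
\[H_n(x)\le 304\eps n+O(1)+\nu^\Z\{\xi\mid f^n_\xi\text{ is not good}\}\cdot n\log|\supp\nu| .\]
Therefore $\limsup H_n(x)/n\le304\eps$, and $\eps$ was arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
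Assume (1) fails, so that $\mu(Z_*(f))>0$ for some $f\in\Gamma$. By Proposition \ref{prop:dim}, the pointwise dimension of $\mu$ is less than $2$ on a set of positive measure. So $\mu$ is not absolutely continuous, and by ergodicity it is singular.

The sets $Z_*(\gamma f\gamma\inv)=\gamma Z_*(f)$, for $\gamma\in\Gamma$, cover almost all of $M$. Applying Lemma \ref{lem:main} to each conjugate of $f$ shows that $\Gamma$ is discrete at almost every point of every chart. Propositions \ref{prop:count} and \ref{prop:liouville} give (2). \qed

\section{Proof of Lemma \ref{lem:main}: preparatory lemmas}\label{sec:prep}

In this section and the next, fix $\Gamma$, $\mu$, $f$ and $U$ as in Lemma \ref{lem:main}. Write $Z=Z(f)$ and $Z_*=Z_*(f)$. Choose $\Lambda>0$ so that, in charts, the first and second derivatives of $f^{\pm k}$ are bounded by $e^{\Lambda k}$ for all $k\ge1$.

For a Lyapunov regular point $x\in Z\cap U$ and $v\in\R^2$, write $v=v^u+v^s$ for the decomposition along $E^u(x)\oplus E^s(x)$. For $r,\theta>0$ define the \emph{boxes}
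\begin{align*}
R^s(x,r,\theta)&=\{x+v\mid |v^s|\le r,\ |v^u|\le r^{1+\theta}\},\\
R^u(x,r,\theta)&=\{x+v\mid |v^u|\le r,\ |v^s|\le r^{1+\theta}\}.
\end{align*}
Put
\[\theta_0(x)=\frac{a+b}{2(1+\Lambda+a+b)}<\frac12 .\]
The functions $a,b,\delta,\delta^u,\delta^s$ are evaluated at $x$ unless indicated otherwise. Constants and $o(\cdot)$ terms may depend on $x$.

\subsection{Bounds on measures of boxes}

\begin{lemma}\label{lem:box}
Let $G\subset Z\cap U$ be measurable. For $\mu$-a.e.\ $x\in G$ and every $0<\theta\le\theta_0(x)$, as $r\to0$,
\[\mu(G\cap R^s(x,r,\theta))\ge r^{\delta+\theta\delta^u+o(1)},\qquad
\mu(G\cap R^u(x,r,\theta))\ge r^{\delta+\theta\delta^s+o(1)}.\]
\end{lemma}

\begin{proof}
The second estimate is the first one for $f\inv$. To prove the first, we show that the box contains the preimage under $f^k$ of a round ball. We begin with two properties of typical points.

For a measurable set $A$ and $\rho,\kappa>0$,
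\begin{equation}\label{eq:cover}
\mu\{z\in A\mid \mu(A\cap B_M(z,\rho))<\kappa\,\mu(B_M(z,\rho))\}\le C\kappa ,
\end{equation}
where $C$ depends only on $M$. Indeed, the $\rho$-balls centered at a maximal $\rho$-separated subset of the set on the left cover that set with bounded overlap. Apply \eqref{eq:cover} with $A=f^k(G)$, $\rho=e^{-j}$ and $\kappa=j^{-3}$, for all $0\le k\le j$. By the invariance of $\mu$ and the Borel--Cantelli lemma, for a.e.\ $x\in G$, all large $j$, and all $0\le k\le j$,
\begin{equation}\label{eq:dense}
\mu\big(f^k(G)\cap B_M(f^k(x),e^{-j})\big)\ge j^{-3}\mu\big(B_M(f^k(x),e^{-j})\big).
\end{equation}

Next fix a rational $\eps>0$, and let $Z_i$ be the set of $z\in Z$ such that $\mu(B_M(z,\rho))\ge\rho^{\delta(z)+\eps}$ for all $\rho\le1/i$. By Proposition \ref{prop:dim}, these sets exhaust $Z$ up to a null set. By the pointwise ergodic theorem, a.e.\ $x\in Z$ visits some $Z_i$ with positive frequency. In particular, the ratio of consecutive visiting times tends to $1$.

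Fix $x$ with these properties and write $r=e^{-t}$. As $t\to\infty$, choose integers
\[k=\frac{\theta t}{a+b}+o(t)\quad\text{with }f^k(x)\in Z_i,\qquad j=\lceil t+bk+\eps t\rceil .\]
Since $\theta\le\theta_0$, we have $k\le j$ for large $t$, and
\begin{equation}\label{eq:linear}
\Lambda k+\theta t\le t/2+o(t).
\end{equation}

Let $y\in f^{-k}\big(B_M(f^k(x),e^{-j})\big)$. By \eqref{eq:linear} and Taylor's formula, $y\in U$ and
\[y-x=D_{f^k(x)}f^{-k}\,\zeta+O(e^{\Lambda k-2j})\qquad\text{for some vector with }|\zeta|=O(e^{-j}).\]
By \eqref{eq:linear} again, the error term is $o(r^{1+\theta})$. By Oseledets' theorem, the angle between $E^u$ and $E^s$ at $f^k(x)$ is at least $e^{-o(k)}$. The map $D_{f^k(x)}f^{-k}$ multiplies lengths on these lines by $e^{-ak+o(k)}$ and $e^{bk+o(k)}$, respectively. Hence the main term has stable and unstable components of norm at most
\[e^{-j+bk+o(t)}\le r\,e^{-\eps t+o(t)}\qquad\text{and}\qquad e^{-j-ak+o(t)}\le r^{1+\theta}e^{-\eps t+o(t)}.\]
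So $y\in R^s(x,r,\theta)$ once $t$ is large. Using \eqref{eq:dense} and $f^k(x)\in Z_i$,
\[\mu(G\cap R^s(x,r,\theta))\ge j^{-3}e^{-j(\delta+\eps)}.\]
Now $j/t\to1+\theta b/(a+b)+\eps$, and $\delta b/(a+b)=h/a=\delta^u$. Letting $\eps\to0$ proves the estimate.
\end{proof}

\subsection{Non-concentration near lines}

\begin{lemma}\label{lem:line}
Let $G\subset Z\cap U$ be measurable. For $\mu$-a.e.\ $x\in G$ there is $r_0>0$ with the following property. For every $0<r<r_0$ and every nonzero linear functional $\varphi$ on $\R^2$, there is $y\in G$ with
\[|y-x|\le r\qquad\text{and}\qquad|\varphi(y-x)|\ge r^{3/2}\|\varphi\|.\]
\end{lemma}

\begin{proof}
Let $x$ satisfy Proposition \ref{prop:dim} and Lemma \ref{lem:box}, and put $\theta=\theta_0(x)$. Normalize $\|\varphi\|=1$. There is $c=c(x)>0$ such that the restriction of $\varphi$ to $E^s(x)$ or to $E^u(x)$ has norm at least $c$. By symmetry, assume the former.

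Let $R=R^s(x,r/2,\theta)$, so that $|y-x|\le r$ on $R$. If $x+v\in R$ and $|\varphi(v)|\le r^{1+\theta}$, then
\[c|v^s|\le|\varphi(v)|+|v^u|\le2r^{1+\theta}.\]
All such points therefore lie in $B(x,Cr^{1+\theta})$, with $C$ independent of $\varphi$. This ball has measure $r^{\delta+\theta\delta+o(1)}$, whereas $\mu(G\cap R)\ge r^{\delta+\theta\delta^u+o(1)}$. Since $\delta-\delta^u=\delta^s>0$, the ball does not contain $G\cap R$ when $r$ is small. Any $y\in G\cap R$ outside it has $|\varphi(y-x)|>r^{1+\theta}\ge r^{3/2}$.
\end{proof}

\subsection{Absence of almost translations}

\begin{definition}
An element $g\in\Gamma$ is an \emph{almost translation of size $\eta>0$} at $x\in U$ if
\begin{enumerate}
\item $|g(x)-x|=\eta$ and $\|D_xg-I\|\le\eta^{1/6}$;
\item $g$ maps $B(x,\eta^{3/4})\subset U$ into $U$, and $\|D^2g\|\le\eta^{-1/2}$ on this ball.
\end{enumerate}
\end{definition}

The difference from being close to the identity is that the derivatives are now controlled by the actual displacement.

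\begin{lemma}\label{lem:translation}
For $\mu$-a.e.\ $x\in Z_*\cap U$, there is $\eta_0>0$ such that $\Gamma$ contains no almost translation at $x$ of size less than $\eta_0$.
\end{lemma}

\begin{proof}
Let $x$ satisfy Proposition \ref{prop:dim} and Lemma \ref{lem:box} with $G=Z\cap U$. Let $g$ be an almost translation of small size $\eta$, and put $v=g(x)-x$. One of $|v^u|$ and $|v^s|$ is at least $\eta/2$. By symmetry, assume $|v^u|\ge\eta/2$.

Put $\theta=\min\{\theta_0(x),1/20\}$, and define $r$, $K$ and $R$ by
\[r^{1+\theta}=\eta/20,\qquad K=\lfloor r/\eta\rfloor=\lfloor r^{-\theta}/20\rfloor,\qquad R=R^s(x,r,\theta).\]
For small $\eta$ we have $\eta\le r$ and $4r\le\eta^{3/4}$. On $B(x,4r)$ we then have $\|Dg-I\|\le\eta^{1/6}+\eta^{1/4}\le2\eta^{1/6}$, and so
\[|g(y)-y-v|\le8r\eta^{1/6}\qquad\text{for }y\in B(x,4r).\]
The total error over $K$ steps is at most
\[8Kr\eta^{1/6}\le8(r/\eta)^2\eta^{7/6}\le r^{-2\theta}\eta^{7/6}\le\eta^{16/15}.\]
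Points of $R$ are within $2r$ of $x$, and $K\eta\le r$. It follows by induction that, for $y\in R$ and $0\le i\le K$,
\[g^i(y)\in B(x,4r)\qquad\text{and}\qquad|g^i(y)-y-iv|\le\eta^{16/15}.\]
In particular, every $z\in g^i(R)$ satisfies
\[|(z-x)^u-iv^u|\le\eta/20+O(\eta^{16/15})<|v^u|/2 .\]
So $R,g(R),\dots,g^K(R)$ are disjoint subsets of $B(x,4r)$. Since $g$ preserves $\mu$, they have equal measure, and
\[r^{\delta+o(1)}=\mu(B(x,4r))\ge(K+1)\mu(R)\ge r^{\delta-\theta(1-\delta^u)+o(1)}.\]
The error terms do not depend on $g$. As $\delta^u<1$, this is impossible for small $\eta$. When $|v^s|\ge\eta/2$, we use the box $R^u$ and the inequality $\delta^s<1$.
\end{proof}

\section{Proof of Lemma \ref{lem:main}}\label{sec:proof}

An element close to the identity at $x$ need not be an almost translation, because $x$ may be extremely close to one of its fixed points. In that case we move to a nearby point where the displacement is larger.

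\subsection{Step 1: Choice of $G$ and $x$}
For $i\in\N$, let $G_i$ be the set of points of $Z_*\cap U$ at which $\Gamma$ contains no almost translation of size less than $1/i$. These sets are measurable, since $\Gamma$ is countable. By Lemma \ref{lem:translation}, they exhaust $Z_*\cap U$ up to a null set. It therefore suffices to fix $G=G_i$ and a point $x\in G$ satisfying Lemma \ref{lem:line} for $G$, and to prove that $\Gamma$ is discrete at $x$.

Let $\tau$ be small, depending only on $x$ and $G$. Suppose that $g\in\Gamma$ is $\tau$-close to the identity at $x$ and that $g(x)\neq x$. Put
\[\eta=|g(x)-x|\in(0,\tau],\qquad A=D_xg-I,\qquad\beta=\|A\|\le\tau .\]

\subsection{Step 2: Bound on the displacement at $x$}
We have $\eta^{3/4}\le\tau^{1/10}$ and $\tau^{-1/10}\le\eta^{-1/2}$. If $\beta\le\eta^{1/6}$, then $g$ is an almost translation at $x$ of size $\eta<1/i$, contrary to $x\in G$. Hence
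\begin{equation}\label{eq:small}
0<\eta<\beta^6 .
\end{equation}

\subsection{Step 3: Choice of $y$}
Choose a functional $\ell$ of norm one such that $\varphi=\ell\circ A$ has norm $\beta$. Lemma \ref{lem:line}, with $r=\beta^3$, gives $y\in G$ such that
\[|y-x|\le\beta^3\qquad\text{and}\qquad\beta^{11/2}\le|A(y-x)|\le\beta^4 .\]
On $B(x,\tau^{1/10})$ we have $\|D^2g\|\le\tau^{-1/10}\le\beta^{-1/10}$. By Taylor's formula and \eqref{eq:small},
\[|g(y)-y-A(y-x)|\le\eta+\beta^{-1/10}|y-x|^2\le2\beta^{59/10}.\]
Since $59/10>11/2$ and $\beta$ is small, the displacement $\eta'=|g(y)-y|$ satisfies
\begin{equation}\label{eq:etaprime}
\tfrac12\beta^{11/2}\le\eta'\le2\beta^4 .
\end{equation}

\subsection{Step 4: Bounds on derivatives at $y$}
By \eqref{eq:etaprime}, for small $\beta$,
\[\|D_yg-I\|\le\beta+\beta^{29/10}\le2\beta\le2^{-1/6}\beta^{11/12}\le(\eta')^{1/6}.\]
Moreover, $B(y,(\eta')^{3/4})\subset B(x,3\beta^3)\subset B(x,\tau^{1/10})$, and on this ball
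\[\|D^2g\|\le\beta^{-1/10}\le(\eta')^{-1/2}.\]
Thus $g$ is an almost translation at $y$, of size $0<\eta'\le2\tau^4<1/i$. This contradicts $y\in G$ and proves Lemma \ref{lem:main}. \qed

\section{Proofs of Theorems \ref{thm:area}, \ref{thm:analytic}, and \ref{thm:random}}

We first record an observation. Let $f$ preserve area, and let $\mu$ be an $f$-invariant probability measure with $\mu(Z_*(f))=0$. Then
\begin{equation}\label{eq:acZ}
\mu|_{Z(f)}\text{ is absolutely continuous.}
\end{equation}
Indeed, $a=b$ on $Z(f)$, so $\delta^u=\delta^s=1$ at $\mu$-a.e.\ point of $Z(f)$. Almost every ergodic component of $\mu|_{Z(f)}$ is then SRB for both $f$ and $f\inv$. By Lemma \ref{lem:ac} with $\nu=\delta_f$, these components are absolutely continuous, and hence so is their integral.

\subsection{Proof of Theorem \ref{thm:area}}
If the action is not hyperfinite, then $\mu(Z_*(f))=0$ by Theorem \ref{thm:main}. Since $h_\mu(f)>0$, we have $\mu(Z(f))>0$. By \eqref{eq:acZ}, the absolutely continuous part of $\mu$ is nonzero. It is $\Gamma$-invariant, so it equals $\mu$ by ergodicity. If $\Gamma$ preserves area, the density of $\mu$ with respect to the invariant area is $\Gamma$-invariant, and therefore constant $\mu$-almost everywhere. \qed

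\subsection{Proof of Theorem \ref{thm:analytic}}
A non-amenable group has a finitely generated non-amenable subgroup, and a finitely supported symmetric generating measure on that subgroup has positive Avez entropy \cite{KV}. So in either case of the theorem there is a finitely supported symmetric $\nu$ on $\Gamma$ with $\lim H(\nu^{*n})/n>0$.

Suppose $\mu(Z_*(f))>0$ for some $f\in\Gamma$. Let $\Gamma_1$ be the group generated by $f$ and $\supp\nu$. Choose a $\Gamma_1$-ergodic component $\mu_1$ of $\mu$ with $\mu_1(Z_*(f))>0$. We claim that $\Gamma_1$ acts essentially freely on $(M,\mu_1)$.

Let $g\in\Gamma_1$ be nontrivial. As $M$ is connected, the fixed set of $g$ lies locally in the zero set of a nonzero analytic function. Each zero of such a function is a regular zero of the function or of one of its partial derivatives. So the fixed set is covered by countably many compact, smoothly embedded arcs, each contained in a chart. Let $J$ be such an arc and $x\in J$. If $\varphi$ vanishes on $T_xJ$, then $|\varphi(y-x)|=O(|y-x|^2)$ for $y\in J$. Lemma \ref{lem:line}, applied with $G=J\cap Z(f)$, shows that $\mu_1(J\cap Z(f))=0$.

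The set of points with nontrivial stabilizer in $\Gamma_1$ is thus invariant and meets $Z(f)$ in a null set. By ergodicity it is null, which proves the claim.

It follows that $H_n(x)=H(\nu^{*n})$ for $\mu_1$-a.e.\ $x$, so the action is not Liouville. This contradicts Theorem \ref{thm:main}. Hence $\mu(Z_*(f))=0$ for every $f\in\Gamma$. If $\Gamma$ preserves area, \eqref{eq:acZ} shows that the singular part of $\mu$ gives no mass to $Z(f)$, and so has zero entropy for $f$. \qed

\subsection{Proof of Theorem \ref{thm:random}}
Put $h=h_\mu(\nu)$, $a=\lambda^+$ and $b=-\lambda^-$. As before, $0<h\le\min\{a,b\}$, and we define the constants $\delta^u,\delta^s,\delta$ as in Section \ref{sec:dim}. The measure $\mu$ is SRB for $\nu$ if and only if $\delta^u=1$, and for $\check\nu$ if and only if $\delta^s=1$ \cite[Chapter VI]{LQ}. Since $\mu$ is invariant, its sample measures all equal $\mu$. The random version of Proposition \ref{prop:dim}, proved in \cite{QQX,LX}, therefore gives
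\[\mu(B_M(x,r))=r^{\delta+o(1)}\qquad\text{for $\mu$-a.e.\ }x.\]

Suppose $\delta^u<1$ and $\delta^s<1$. Then $\mu$ is singular. Fix a typical $\xi$. In Sections \ref{sec:prep} and \ref{sec:proof}, take $Z=Z_*=M$ and replace $f^k$, $E^u$, $E^s$ by $f^k_\xi$, $E^u_\xi$, $E^s_\xi$. Apart from the dimension formula, those sections use only the following facts about the maps $f^k$:
\begin{itemize}
\item they preserve $\mu$, and their derivatives of order at most two are bounded by $e^{\Lambda|k|}$;
\item Oseledets' theorem holds at almost every point;
\item almost every point visits some $Z_i$ with positive frequency, in forward and in backward time.
\end{itemize}
The first holds for $f^k_\xi$ because $\nu$ is finitely supported. The other two hold for almost every $(\xi,x)$, by the multiplicative and pointwise ergodic theorems for $F$.

Hence $\Gamma_\nu$ is discrete at almost every point of every chart, and the action is hyperfinite by Propositions \ref{prop:count} and \ref{prop:liouville}. This proves the first assertion. If $\Gamma_\nu$ preserves area, then $a=b$. For a non-hyperfinite action we then have $\delta^u=\delta^s=1$, and Lemma \ref{lem:ac} shows that $\mu$ is absolutely continuous. \qed

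\end{document}
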